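\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\core}{\mathcal{K}}
\newcommand{\OM}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\zt}{\zeta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

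\begin{document}

\title[Teichm\"uller domains]{Teichm\"uller domains: no convex boundary points, and no smooth ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\OM\subset\C^N$, $N\geq 2$, be a bounded domain that is biholomorphic to a Teichm\"uller
space. We show that $\OM$ is not locally convex at any boundary point, in any local holomorphic
coordinates. This settles the local form of a problem of Siu. It extends both Markovic's theorem,
which excludes global convexity, and the theorem of Gupta--Seshadri, which excludes local strict
convexity. We also show that no open piece of $\bdy\OM$ is a smooth hypersurface. Both proofs rely
on a test for product structure that uses Fatou's boundary values along a proper axis of a polydisc.
\end{abstract}

\keywords{Teichm\"uller space, convex domains, Kobayashi metric, boundary values, scaling}
\subjclass[2020]{Primary: 32G15, 32F45; Secondary: 30F60, 32H02}

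\maketitle

\section{Introduction and statement of results}\label{S:intro}

A \emph{Teichm\"uller domain} is a bounded domain in $\C^N$ that is biholomorphic to the
Teichm\"uller space $\T_{g,n}$ of hyperbolic Riemann surfaces of genus $g$ with $n$ punctures,
where $N=3g-3+n$. The Bers embeddings are the standard examples. They were also among the first
examples of domains whose squeezing function is bounded below \cite{LSY}, a property that they
share with bounded convex domains. When $N=1$, every bounded simply connected domain is a
Teichm\"uller domain. This paper asks how regular a piece of the boundary of a Teichm\"uller
domain can be when $N\geq2$.

\subsection{Convex boundary points}
Siu \cite{Siu} raised the problem of showing that Teichm\"uller space is not biholomorphic to a
bounded convex domain. Markovic \cite{Mar} solved it for closed surfaces by proving that the
Carath\'eodory and Kobayashi metrics of $\T_{g,0}$ differ; see \cite{GM} for punctured surfaces.
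Gupta--Seshadri \cite{GS} proved a local theorem: a domain biholomorphic to $\T_{g,0}$, $g\geq 2$,
is not locally \emph{strictly} convex at any boundary point. These results leave open whether
strictness can be dropped; we refer to \cite{GS,GS2} for a discussion.

Let us call a domain $\OM$ \emph{locally convexifiable} at $p\in\bdy\OM$ if there is an injective
holomorphic map $\chi:U\to\C^N$, defined on a neighbourhood of $p$, such that $\chi(U\cap\OM)$ is
convex. No smoothness of $\bdy\OM$ is assumed.

\begin{theorem}\label{T:convex}
Let $\OM\subset\C^N$, $N\geq2$, be a Teichm\"uller domain. Then $\OM$ is not locally
convexifiable at any point of $\bdy\OM$.
\end{theorem}

The difficulty lies in the complex affine discs that a convex piece of $\bdy\OM$ may contain.
Such discs can leave $U$, so that rescaling no longer gives a convex picture of the whole of
Teichm\"uller space. Moreover, there is no a priori reason for the orbits of the mapping class
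group to accumulate on such a piece. Our proof allows the rescaling to take place arbitrarily far
out in the thin part. It does not use Markovic's theorem.

\subsection{Smooth boundary points}
A theorem of Zimmer \cite{Zi} on domains with finite-volume quotients shows that the \emph{whole}
boundary of a Teichm\"uller domain cannot be of class $\mathcal{C}^2$ when $N\geq 2$. For recent
work on finite-volume quotients of domains with piecewise smooth boundary, see Pu--Wang \cite{PW}.
Our second theorem is local, and it makes no assumption on the Levi form.

\begin{theorem}\label{T:smooth}
Let $\OM\subset\C^N$, $N\geq2$, be a Teichm\"uller domain. Then no non-empty relatively open
subset of $\bdy\OM$ is a $\mathcal{C}^\infty$-smooth real hypersurface.
\end{theorem}

\begin{remark}
One cannot replace ``smooth'' by ``topological'' here. The Bers fibre space over $\T_{g,n}$ is a
Teichm\"uller domain for $\T_{g,n+1}$ \cite{Be73}. The part of its boundary that lies over
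$\T_{g,n}$ is swept out by a holomorphic motion of a circle, so it is a topological hypersurface.
We do not decide whether a piece of the boundary can be of class $\mathcal{C}^1$, or Lipschitz.
\end{remark}

One step in both proofs resembles an argument of Bharali--Borah--Gorai \cite[Proposition~3.1]{BBG},
who build on work of Alexander and Kubota. To detect product structure, they compose an embedding
into the ball with a holomorphic map of a polydisc whose axes are proper, and pass to Fatou's
boundary values along those axes. Our test also uses boundary values, with a product of Bers embeddings in place
of the ball. Its outcome, Proposition~\ref{P:key}, is that the complex directions lying in a
rescaled boundary are exactly the directions of some of the factors of the product. Three
ingredients are borrowed. The rigidity of discs in one Teichm\"uller space goes back to Shiga
\cite{Sh} and Tanigawa \cite{Ta}. The rescaling of convex domains is Frankel's \cite{Fr}, and
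playing it off against Royden's theorem is the strategy of \cite{GS}. Finally,
Proposition~\ref{P:limit} is a holomorphic counterpart of Minsky's product regions theorem
\cite{Mi}.

Section~\ref{S:teich} collects what we need from Teichm\"uller theory. Section~\ref{S:complex}
contains the lemmas common to both proofs, and Section~\ref{S:models} those on convex domains.
The theorems are proved in Sections~\ref{S:convex} and~\ref{S:smooth}.

\section{Essential results on Teichm\"uller spaces}\label{S:teich}

We write $\Hp$ for the upper half-plane and $\kappa_M$ for the Kobayashi--Royden metric of $M$.
For a holomorphic map $\iota:M\to P$ we put
$\iota^*\kappa(q;v):=\kappa_P(\iota(q);d\iota_q v)$. The letter $c$ denotes positive constants
that may change from line to line.

A \emph{Teichm\"uller product} is a finite product $P=\prod_i\T_i$ of Teichm\"uller spaces of
positive dimension. The disc, being $\T_{1,1}$, may occur as a factor. Unless we say otherwise,
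each factor is realised by a Bers embedding. If $I$ is a set of indices, then
$P_I:=\prod_{i\in I}\T_i$, and $\iota_I$ is the corresponding component of a map $\iota$ into $P$.
Recall that $\kappa_P$ is the maximum of the metrics of the factors.

\begin{result}[Royden \cite{Ro}, Earle--Kra \cite{EK}]\label{R:royden}
The Kobayashi distance of a Teichm\"uller space $\T$ is the Teichm\"uller distance. It is
complete, so $\T$ is taut and pseudoconvex. If $\dim\T\geq2$, then $\Aut(\T)$ is discrete.
\end{result}

\subsection{The Bers boundary}
Let $\Lambda$ be a torsion-free Fuchsian group of finite covolume acting on the lower half-plane
$\Hp^-$. The Bers embedding realises $\T$ as a bounded contractible domain in the space
$\C^{\dim\T}$ of cusp forms of weight $4$ for $\Lambda$. For each such form $\varphi$, let
$f_\varphi$ be the meromorphic function on $\Hp^-$ with Schwarzian derivative $\varphi$ and with a
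prescribed $2$-jet at a base point. Let $m_\varphi:\Lambda\to{\rm PSL}_2(\C)$ be its monodromy.
Both depend holomorphically on $\varphi\in\C^{\dim\T}$. We call $\varphi\in\bdy\T$
\emph{degenerate} if $\tr^2m_\varphi(\gamma)\neq4$ for every hyperbolic $\gamma\in\Lambda$.

\begin{result}[Bers \cite{Be70}, Maskit \cite{Mas}]\label{R:bers}
If $\varphi\in\overline\T$, then $f_\varphi$ is univalent and $m_\varphi$ is an isomorphism onto a
Kleinian group. If $\varphi\in\T$, then $\tr^2m_\varphi(\gamma)\neq4$ for every hyperbolic
$\gamma$. If $\varphi$ is degenerate, then $f_\varphi(\Hp^-)$ is the entire region of discontinuity
of $m_\varphi(\Lambda)$, and is therefore dense in the sphere.
\end{result}

\begin{result}[Sullivan \cite{Su}]\label{R:sullivan}
A quasiconformal homeomorphism of the sphere that conjugates a finitely generated Kleinian group
to a Kleinian group, and is conformal on the region of discontinuity, is a M\"obius map.
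\end{result}

\subsection{The thin part}
Let $\Gamma$ be a possibly empty system of $k$ disjoint, non-isotopic, essential simple closed
curves. Adjoin to $\T$ the marked nodal surfaces in which only curves of $\Gamma$ are pinched,
with the topology of the augmented Teichm\"uller space. Let $\mathcal{Q}_\Gamma$ be the quotient of
this space by the group $\Z^k$ of Dehn twists about $\Gamma$.

\begin{result}[Hubbard--Koch \cite{HK}]\label{R:HK}
The space $\mathcal{Q}_\Gamma$ is a complex manifold. The loci $D_\alpha$ on which
$\alpha\in\Gamma$ is pinched are smooth hypersurfaces with normal crossings, and the complement of
their union is the complex manifold $\T/\Z^k$. Their intersection $\mathcal{S}_\Gamma$ is
biholomorphic to the product of the Teichm\"uller spaces of the components of the complement of
$\Gamma$.
\end{result}

When $\Gamma$ is empty, $\mathcal{S}_\Gamma=\mathcal{Q}_\Gamma=\T$. We shall also use the following
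standard facts (see \cite{Wo}). Every hyperbolic surface of a given type has a pants decomposition
whose lengths are bounded in terms of the type. Lengths of closed geodesics change by a factor of
at most $e^{2R}$ over Teichm\"uller distance $R$. Convergence to a nodal surface in the augmented
space means convergence of the Fenchel--Nielsen coordinates of a pants decomposition containing
the pinched curves, with the twists about those curves omitted.

\section{Complex-analytic lemmas}\label{S:complex}

We begin with boundary values in a single Teichm\"uller space. The following lemma is known in
substance \cite{Sh,Ta}; we include its short proof.

\begin{lemma}\label{L:fatou}
Let $\T$ be a Teichm\"uller space and let $B$ be a ball centred at $0$ in some $\C^k$.
\begin{enumerate}[label=$(\alph*)$]
\item A holomorphic map $\varphi:B\to\overline\T$ with $\varphi(0)$ degenerate is constant.
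\item A holomorphic map $f:\Hp\to\T$ has, at almost every point of $\R$, a non-tangential limit
that either lies in $\T$ or is degenerate.
\item Let $\Phi:\Hp\times B\to\T$ be holomorphic. If the non-tangential limits of
$\Phi(\cdot,0)$ lie in $\bdy\T$ on a set of positive measure, then $\Phi$ does not depend on the
second variable.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ We may assume that $B$ is a disc. The maps $f_{\varphi(w)}\circ f_{\varphi(0)}^{-1}$ form a
holomorphic motion of the dense set $f_{\varphi(0)}(\Hp^-)$. By the $\lambda$-lemma \cite{MSS},
they extend to quasiconformal homeomorphisms of the sphere. By continuity, these conjugate
$m_{\varphi(0)}$ to $m_{\varphi(w)}$. They are M\"obius maps by Results~\ref{R:bers}
and~\ref{R:sullivan}. Taking Schwarzian derivatives gives $\varphi(w)=\varphi(0)$.

$(b)$ The limits exist by Fatou's Theorem. For each of the countably many hyperbolic $\gamma$, the
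function $\tr^2m_{f(\zt)}(\gamma)-4$ is bounded, holomorphic and nowhere zero. Hence its boundary
values are non-zero almost everywhere.

$(c)$ By $(b)$, the limit of $\Phi(\cdot,0)$ is degenerate at every point $x$ of a set of positive
measure. For such $x$, every locally uniform limit of the maps $\Phi(x+it,\cdot)$, $t\to0^+$, is
constant by $(a)$. So, for fixed $w$, the bounded holomorphic map $\Phi(\cdot,w)-\Phi(\cdot,0)$ has
boundary values $0$ on a set of positive measure. Thus it vanishes.
\end{proof}

The next proposition is our test for product structure. From now on, $e:=(1,0,\dots,0)\in\C^N$.

\begin{proposition}\label{P:key}
Let $M\subset\C^N$ be a domain, $P$ a Teichm\"uller product of dimension $N$, and $\iota:M\to P$
a holomorphic map. Let $q_0\in\C^N$, write $q_\zt:=q_0+\zt e$, and let $E\subset\C^N$ be a complex
subspace. Suppose that:
\begin{enumerate}[label=$(\roman*)$]
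\item for some $\eps>0$, $q_\zt+v\in M$ for all $\zt\in\Hp$ and all $v\in E$ with $|v|<\eps$;
\item $d\iota$ is invertible at $q_\zt$ for all $\zt\in\Hp$;
\item if $\zt_\nu\in\Hp$ converge to a point of $\R$ and $\iota^*\kappa(q_{\zt_\nu};v_\nu)$ is
bounded, then $\dist(v_\nu,E)\to0$.
\end{enumerate}
Then there is a set $I$ of indices such that $\iota_I(q_\zt+v)$ is independent of $v$, for $\zt$
and $v$ as in $(i)$, and such that $\ker d\iota_I=E$ at every $q_\zt$, $\zt\in\Hp$.
\end{proposition}

\begin{proof}
Let $I$ consist of those $i$ for which $\zt\mapsto\iota_i(q_\zt)$ has non-tangential limits in
$\bdy\T_i$ on a set of positive measure. Lemma~\ref{L:fatou}$(c)$ gives the first assertion, and
hence $E\subset\ker d\iota_I$.

Now let $j\notin I$, and let $a$ be a constant vector tangent to the $j$-th factor. The map
$v(\zt):=(d\iota_{q_\zt})^{-1}a$ is holomorphic on $\Hp$. At almost every $x\in\R$, the
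non-tangential limit of $\iota_j(q_\zt)$ lies in $\T_j$. Therefore
\[
 \iota^*\kappa(q_\zt;v(\zt))=\kappa_{\T_j}(\iota_j(q_\zt);a)
\]
stays bounded as $\zt\to x$ non-tangentially. By $(iii)$, the image of $v$ in $\C^N/E$ has
non-tangential limit $0$ almost everywhere. By the Lusin--Privalov uniqueness theorem, $v$ takes
its values in $E$. The vectors $v(\zt)$ obtained in this way span $\ker d\iota_I$.
\end{proof}

We now show that Teichm\"uller products are closed under passage to limits, in the one sense that
we need. No assumption is made on the position of the images in moduli space.

\begin{proposition}\label{P:limit}
Let $M\subset\C^N$ be a domain homeomorphic to $\R^{2N}$, and let $M_j$ be domains such that each
compact subset of $M$ lies in $M_j$ for all large $j$. Let $\iota_j:M_j\to P$ be holomorphic maps
into a Teichm\"uller product. Then, after passing to a subsequence, there are a Teichm\"uller
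product $P'$ with $\dim P'=\dim P$ and a holomorphic map $\iota:M\to P'$ such that
\[
 \limsup_{j\to\infty}\iota_j^*\kappa(q;v)\leq\iota^*\kappa(q;v)
 \quad\forall (q,v)\in M\times\C^N.
\]
\end{proposition}

\begin{proof}
We may treat one factor at a time, so let $P=\T$. Fix $o\in M$ and put $X_j:=\iota_j(o)$. Compose
the $\iota_j$ with mapping classes and pass to a subsequence so that the lengths and twist angles
of $X_j$, for one fixed pants decomposition, converge to finite limits. Let $\Gamma$ be the set of
pants curves whose lengths tend to $0$, and let $k:=|\Gamma|$. Then $X_j$ converges in
$\mathcal{Q}_\Gamma$ to a point of $\mathcal{S}_\Gamma$.

Any sequence $X_j'$ at bounded distance from $X_j$ also has a subsequence converging to a point of
$\mathcal{S}_\Gamma$. Indeed, the lengths of the curves of $\Gamma$ on $X_j'$ tend to $0$, and those
of the other pants curves stay in a compact subset of $(0,\infty)$. The twist about each of the
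latter is bounded, because a fixed curve that crosses it and misses the other pants curves has
bounded length.

The submanifold $\mathcal{S}_\Gamma$ is Stein and contractible. By Siu's theorem it has a Stein
neighbourhood inside a contractible tubular neighbourhood. There the line bundles of the
$D_\alpha$ are topologically, hence holomorphically, trivial. So $D_\alpha$ has a holomorphic
defining function $t_\alpha$. By the Docquier--Grauert theorem, a smaller neighbourhood admits a
holomorphic retraction $r$ onto $\mathcal{S}_\Gamma$. (For both theorems, see
\cite[Chapter~3]{Fo}.) The map $(t,r)$ is injective on $\mathcal{S}_\Gamma$ and has invertible
differential along it. Thus it maps a neighbourhood $\mathcal{N}$ of $\mathcal{S}_\Gamma$
biholomorphically onto a neighbourhood of $\{0\}\times\mathcal{S}_\Gamma$ in
$\C^k\times\mathcal{S}_\Gamma$.

Let $\bar\iota_j$ be the projection of $\iota_j$ to $\T/\Z^k$, and let $M'\Subset M$ be a simply
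connected domain containing $o$. The set $\iota_j(M')$ stays at bounded distance from $X_j$. Hence
$\bar\iota_j(M')\subset\mathcal{N}$ for large $j$, and $t\circ\bar\iota_j\to0$ uniformly on $M'$.
We can therefore write
\[
 t_\alpha\circ\bar\iota_j=\exp\big(2\pi i(a_{\alpha,j}+b_{\alpha,j}\psi_{\alpha,j})\big),
\]
where $a_{\alpha,j}\in\R$, $b_{\alpha,j}\to+\infty$, and $\psi_{\alpha,j}:M'\to\Hp$ is holomorphic
with $\psi_{\alpha,j}(o)=i$. Put $P':=\Hp^k\times\mathcal{S}_\Gamma$ and
$\Psi_j:=((\psi_{\alpha,j})_\alpha,\,r\circ\bar\iota_j)$. Since $P'$ is taut and $\Psi_j(o)$
converges, a diagonal subsequence converges locally uniformly to a map $\iota:M\to P'$.

Finally, let $P''\Subset P'$ be a domain containing $\iota(q)$. For large $j$, the formula
\[
 \Theta_j(\zt,s):=(t,r)^{-1}\Big(\big(e^{2\pi i(a_{\alpha,j}+b_{\alpha,j}\zt_\alpha)}\big)_\alpha,
 \,s\Big)
\]
defines a holomorphic map $P''\to\T/\Z^k$, and $\Theta_j\circ\Psi_j=\bar\iota_j$ near $q$. The
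covering $\T\to\T/\Z^k$ preserves the Kobayashi--Royden metric. Hence
$\iota_j^*\kappa(q;v)\leq\kappa_{P''}(\Psi_j(q);d\Psi_jv)$. The result follows from the upper
semicontinuity of $\kappa_{P''}$ on letting $P''$ increase to $P'$.
\end{proof}

The last lemma of this section records two standard observations.

\begin{lemma}\label{L:standard}
\begin{enumerate}[label=$(\alph*)$]
\item Let $\OM$ be a bounded domain, $U$ an open set, and $V$ a component of $U\cap\OM$. For each
compact $K\subset U$ there is a $c>0$ such that $\kappa_\OM\geq c\kappa_V$ on $K\cap V$.
\item Let $M\subset\C^N$ be a complete hyperbolic domain and $P$ a Teichm\"uller product of
dimension $N$. A holomorphic map $\iota:M\to P$ with $\iota^*\kappa\geq c\kappa_M$ on $M$ is a
biholomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(a)$, the Schwarz lemma gives a $c>0$ such that every holomorphic map $\D\to\OM$ that sends
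$0$ into $K\cap V$ sends $c\D$ into $U$, hence into $V$. In $(b)$, $\iota$ is a local
biholomorphism. Partial lifts of a smooth path have bounded length, so paths lift by completeness.
Thus $\iota$ is a covering of the simply connected space $P$.
\end{proof}

\section{Convex models and their blow-ups}\label{S:models}

Let $C\subset\C^N$ be a convex domain containing no complex line. For $q\in C$, define
\[
 \core_C(q):=\{v\in\C^N: q+\zt v\in C\ \ \forall\zt\in\overline\D\},
\]
and let $\|\cdot\|_q$ be the norm whose open unit ball is $\core_C(q)$. The sets $\core_C(q)$ are
uniformly bounded when $q$ ranges over a bounded set, since otherwise $C$ would contain a complex
line. It is classical that $C$ is complete hyperbolic \cite{Ba} and that \cite{Gr}
\begin{equation}\label{E:graham}
 \tfrac12\|v\|_q\leq\kappa_C(q;v)\leq\|v\|_q.
\end{equation}
We write points as $(z,w)\in\C\times\C^{N-1}$ and set $\pi(z,w):=w$. Put
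\[
 W_C(q):=\pi(\core_C(q)),\qquad \omega_C(q):=\operatorname{vol}W_C(q).
\]
Convergence $C_j\to C$ of such domains will mean local Hausdorff convergence of their closures.
If $C_j\to C$ and $q_j\to q\in C$, then $\core_{C_j}(q_j)\to\core_C(q)$. So the corresponding norms
converge, and $\omega_{C_j}(q_j)\to\omega_C(q)$.

\begin{definition}\label{D:model}
A \emph{model} of dimension $N$ is a triple $(C,U,\iota)$. Here $C\subset U\subset\C^N$ are convex
domains, $C$ contains no complex line, and $\iota$ is a holomorphic map of $C$ into a Teichm\"uller
product of dimension $N$. We require that for each compact $K\subset U$ there be a $c>0$ such that
\begin{equation}\label{E:model}
 \iota^*\kappa(q;v)\geq c\|v\|_q\quad\forall q\in K\cap C,\ \forall v\in\C^N.
\end{equation}
The model is \emph{rigid} if, for a convex domain $G\subset\C^{N-1}$ and a convex function
$\rho:G\to\R$,
\[
 U=\C\times G,\qquad C=\{(z,w)\in U:\im z>\rho(w)\}.
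\]
A rigid model is \emph{piecewise flat} if $\rho$ is locally affine on a dense open subset of $G$.
\end{definition}

Note that $d\iota$ is everywhere invertible in any model.

We call $p\in U\cap\bdy C$ \emph{admissible} if, after translating $p$ to $0$, the domain $C$ is
given near $0$ by $\im z>\rho(\re z,w)$, where $\rho$ is convex and $x\mapsto\rho(x,0)$ has
derivative $0$ at $0$. By convexity, the one-sided derivatives of $\rho$ in $x$ then tend to $0$ as
$(x,w)\to0$. In a rigid model, every point of $U\cap\bdy C$ is admissible. For
$\xi=(x,w)\in\R\times\C^{N-1}$ near $0$ and small $t\geq0$, we write
\[
 q(\xi,t):=(x+i\rho(\xi)+it,\,w).
\]

\begin{lemma}\label{L:blowup}
Let $p=0$ be an admissible point of a model $(C,U,\iota)$, and let $\xi_j\to0$ and $t_j\to0^+$.
After passing to a subsequence, there are complex affine isomorphisms
\[
 A_j(z,w)=q(\xi_j,0)+(t_jz+\lambda_j(B_jw),\,B_jw)
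\]
and a rigid model $(C',\C\times G',\iota')$, with function $\rho'$, such that:
\begin{enumerate}[label=$(\alph*)$]
\item $A_j^{-1}(C)\to C'$, $0\in G'$ and $\rho'(0)=0$;
\item $A_j$ converges to an affine map $A$ with $A(C')\subset\overline C$ and $A(z,0)=p$ for all
$z$;
\item \eqref{E:model} holds for $\iota'$ with a single constant on the whole of
$C'\cap A^{-1}(p)$.
\end{enumerate}
\end{lemma}

We call any rigid model obtained in this way a \emph{blow-up at $p$}.

\begin{proof}
Let $\core_j:=\core_C(q(\xi_j,t_j))$. By admissibility, $\core_j\cap\C e$ is a disc of radius
between $t_j/2$ and $t_j$ for large $j$. The Hahn--Banach theorem gives a linear form $\lambda_j$
with $|z-\lambda_j(w)|\leq t_j$ on $\core_j$. By John's theorem, there is a complex linear
isomorphism $B_j$ with
\[
 \{|w|<1\}\subset B_j^{-1}\pi(\core_j)\subset\{|w|\leq N\}.
\]
Put $C_j:=A_j^{-1}(C)$. The convex set $\core_{C_j}(i,0)$ lies in $\{|z|\leq1,\ |w|\leq N\}$. It
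contains the disc $\{|z|<1/2,\ w=0\}$, and its projection contains $\{|w|<1\}$. Hence it contains
a fixed ball. So a subsequence of $C_j$ converges to a convex domain $C'\ni(i,0)$. As
$\core_{C'}(i,0)$ is bounded, $C'$ contains no complex line.

By admissibility, each point of $\Hp\times\{0\}$ lies in $C_j$ for large $j$, whereas
$(0,0)\notin C_j$. Thus $C'$ is invariant under translation by $\zt e$ for all $\zt$ with
$\im\zt\geq0$. So $C'$ has the rigid form over $G':=\pi(C')$, with $\rho'(0)=0$. This is $(a)$.

The linear part of $A_j$ maps a fixed ball into $\core_j$, so it is bounded. Passing to a further
subsequence gives $(b)$. In particular, $A$ does not depend on $z$. If $w\in G'$, then
$(1+\eps)w\in G'$ for some $\eps>0$. So $A(z,w)$ is a convex combination of $p\in U$, with positive
weight, and a point of $\overline U$. Hence $A(\C\times G')\subset U$.

Let $\iota'$ be given by Proposition~\ref{P:limit}, applied to the maps $\iota\circ A_j$. Given a
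compact set $L\subset U$, let $c$ be the constant in \eqref{E:model} for a compact neighbourhood of
$L$ in $U$. If $q\in C'\cap A^{-1}(L)$, then $A_jq$ eventually lies in that neighbourhood.
Therefore $(\iota')^*\kappa(q;v)\geq c\|v\|_q$. Taking $L=A(K)$ for compact
$K\subset\C\times G'$ shows that we have a model. Taking $L=\{p\}$ gives $(c)$.
\end{proof}

For a rigid model and $w\in G$, let $E(w)$ be the set of $v\in\C^N$ such that
$(i\rho(w),w)+\zt v\in\overline C$ for all small $\zt\in\C$. By convexity, $E(w)$ is a complex
subspace, and
\begin{equation}\label{E:face}
 \rho(w+u)=\rho(w)+\im b\quad\text{for all sufficiently small }(b,u)\in E(w).
\end{equation}
In particular, $\pi$ is injective on $E(w)$. Also, $\rho$ is affine near $w$ if and only if
$\pi(E(w))=\C^{N-1}$.

\begin{lemma}\label{L:faces}
In a rigid model, the hypotheses of Proposition~\ref{P:key} hold for $q_0=(i\rho(w),w)$ and
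$E=E(w)$, for every $w\in G$.
\end{lemma}

\begin{proof}
Condition $(i)$ follows from \eqref{E:face}, and $(ii)$ holds in every model. In the situation of
$(iii)$, the numbers $\|v_\nu\|_{q_{\zt_\nu}}$ are bounded, by \eqref{E:model}. So the $v_\nu$ are
bounded. Any cluster value $v$ is the direction of a complex disc in $\overline C$ centred at
$\lim q_{\zt_\nu}$. As $C$ is invariant under real translations of $z$, we get $v\in E(w)$.
\end{proof}

The next lemma says that a crease in a blow-up remains visible at all large heights.

\begin{lemma}\label{L:crease}
Let $(C',\C\times G',\iota')$ be a piecewise flat blow-up. Then either $\rho'$ is affine on $G'$,
or $\omega_{C'}(it,0)\geq ct$ for all $t\geq1$.
\end{lemma}

\begin{proof}
Suppose that $\rho'$ is not affine. Then there are two open sets on which it equals
$\im\ell_1$ and $\im\ell_2$ respectively, up to constants, where $\ell_1\neq\ell_2$ are complex
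linear forms. On the first set, $E(w)$ is the hyperplane $E_1:=\{z=\ell_1(w)\}$. By
Lemma~\ref{L:faces} and Proposition~\ref{P:key}, there is a one-dimensional factor $\T_{i_1}$ such
that $d\iota'_{i_1}$ annihilates $E_1$ on an open subset of $C'$. By the identity theorem, it does
so everywhere. In the same way, we get a one-dimensional factor $\T_{i_2}$ for
$E_2:=\{z=\ell_2(w)\}$. As $d\iota'$ is invertible, $i_1\neq i_2$.

At $q=(it,0)$, choose $v=(b,u)$ such that $d\iota'v$ is tangent to the factor $\T_{i_1}$ and has
Kobayashi length $1$. Then $b=\ell_2(u)$, and
\[
 d\iota'_{i_1}v=(b-\ell_1(u))\,d\iota'_{i_1}e.
\]
Since $(\iota')^*\kappa(q;e)\leq\|e\|_q=1/t$, we obtain $|(\ell_2-\ell_1)(u)|\geq t$. On the other
hand, $\|v\|_q$ is bounded independently of $t$, by Lemma~\ref{L:blowup}$(c)$. Thus the convex set
$W_{C'}(it,0)$ contains a vector of length at least $ct$. For $t\geq1$ it also contains the fixed
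open set $W_{C'}(i,0)$. The estimate follows.
\end{proof}

We can now pass from flatness of the blow-ups to exact flatness of the original boundary.

\begin{proposition}\label{P:patch}
Let $p=0$ be an admissible point of a model of dimension $N\geq2$. Suppose that every blow-up at
$p$ is piecewise flat. Then, arbitrarily near $p$, there is a point of $\bdy C$ near which
$\rho(\re z,w)-\im z$ is a function of $z-\lambda(w)$ alone, for some complex linear form
$\lambda$. If the model is rigid, then $\rho$ is affine near the corresponding point of $G$.
\end{proposition}

\begin{proof}
Put $\theta:=2^{1/3}$ and
\[
 \sigma(\xi,t):=\frac{\omega_C(q(\xi,2t))}{\omega_C(q(\xi,t))}.
\]
This function is continuous. Ratios of values of $\omega$ are unchanged by the maps $A_j$ of
Lemma~\ref{L:blowup}, since these preserve the fibres of $\pi$.

\smallskip
\noindent\emph{Step 1: slow variation persists.} We claim that there is an $m\in\mathbb{N}$ such
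that, whenever $|\xi|<1/m$ and $2^{m+1}t<1/m$,
\begin{equation}\label{E:persist}
 \sigma(\xi,2^lt)<\theta\ \text{ for }l=1,\dots,m\quad\Longrightarrow\quad\sigma(\xi,t)<\theta.
\end{equation}
If not, choose a counterexample $(\xi_j,t_j)$ for $m=j$, and blow up along this sequence. The
function $\omega'(s):=\omega_{C'}(is,0)$ then satisfies
\[
 \omega'(2^{l+1})\leq\theta\,\omega'(2^l)\ \ \forall l\geq1,\qquad
 \omega'(2)\geq\theta\,\omega'(1).
\]
By the first inequality and Lemma~\ref{L:crease}, $\rho'$ is affine. A shear in $z$ then maps $C'$
onto $\Hp\times G'$, so $\omega'$ is constant. This contradicts the second inequality.

\smallskip
\noindent\emph{Step 2: slow variation occurs.} Take any blow-up at $p$, and choose $w_1\in G'$ such
that $\rho'$ is affine near $w_1$. We may take $w_1$ as close to $0$ as we wish, so that $A(0,w_1)$
is as close to $p$ as we wish. The function $s\mapsto\omega_{C'}(i\rho'(w_1)+is,w_1)$ is
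non-decreasing. By \eqref{E:face}, it has a positive limit as $s\to0^+$. So we can fix $s>0$ such
that the ratio of its values at $2^{l+1}s$ and $2^ls$ is less than $\theta$ for $l=1,\dots,m$.

Choose real numbers $y_j\to\rho'(w_1)$ with $(iy_j,w_1)\in\bdy(A_j^{-1}(C))$, and write
$A_j(iy_j,w_1)=q(\xi_j',0)$. For large $j$, the hypothesis of \eqref{E:persist} holds at
$(\xi_j',st_j)$. Fix such a $j$ and put $t_0:=st_j$. By continuity, that hypothesis holds at
$(\xi,t_0)$ for all $\xi$ in a small ball $O$ about $\xi_j'$. Applying \eqref{E:persist}
repeatedly, we get
\[
 \omega_C(q(\xi,t))\geq ct^{1/3}\quad\text{for }\xi\in O,\ t=2^{-l}t_0,\ l\geq0.
\]
The sets $W_C(q(\xi,t))$ are convex, symmetric and uniformly bounded, so their volumes are at most
a constant times their inradii. Hence, for the same $\xi$ and $t$,
\begin{equation}\label{E:inradius}
 W_C(q(\xi,t))\supset\{u:|u|\leq ct^{1/3}\}.
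\end{equation}

\smallskip
\noindent\emph{Step 3: the complex tangent hyperplane is constant over $O$.} Let $g_\xi$ be any
subgradient of $\rho$ at $\xi\in O$. We can write
\[
 \im z-g_\xi\cdot(\re z,w)=\im\big(\alpha_\xi(z-\lambda_\xi(w))\big),
\]
where $\lambda_\xi$ is a complex linear form and $\re\alpha_\xi=1$. By convexity, this real-linear
form is larger on all of $C$ than at $q(\xi,0)$. At $q(\xi',t)$ the excess equals
$h(\xi,\xi')+t$, where
\[
 0\leq h(\xi,\xi'):=\rho(\xi')-\rho(\xi)-g_\xi\cdot(\xi'-\xi)
 \leq(g_{\xi'}-g_\xi)\cdot(\xi'-\xi).
\]
Since $|\alpha_\xi|\geq1$, every $(b,u)\in\core_C(q(\xi',t))$ satisfies
$|b-\lambda_\xi(u)|\leq h(\xi,\xi')+t$. Similarly, $|b-\lambda_{\xi'}(u)|\leq t$. By
\eqref{E:inradius},
\[
 ct^{1/3}\,\|\lambda_\xi-\lambda_{\xi'}\|\leq h(\xi,\xi')+2t.
\]
Divide the segment $[\xi,\xi']$ into $\nu$ equal parts and add these inequalities over the parts.
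The upper bounds for $h$ telescope, and we obtain
\[
 ct^{1/3}\,\|\lambda_\xi-\lambda_{\xi'}\|\leq
 \nu^{-1}(g_{\xi'}-g_\xi)\cdot(\xi'-\xi)+2\nu t.
\]
With $\nu=\lceil t^{-1/2}\rceil$, this gives $\|\lambda_\xi-\lambda_{\xi'}\|=O(t^{1/6})$. Letting
$t\to0$, we see that $\lambda_\xi$ is one and the same form $\lambda$, for all $\xi\in O$ and all
choices of subgradient.

Thus, over $O$, every subgradient of the convex function $\rho(\re z,w)-\im z$ annihilates the
hyperplane $\{z=\lambda(w)\}$. This proves the first assertion. In the rigid case, it says that
$\rho-\im\lambda$ is locally constant.
\end{proof}

\section{The proof of Theorem~\ref{T:convex}}\label{S:convex}

Our aim is to show that the hypothesis of Proposition~\ref{P:patch} always holds. We first deal
with the models that cover the whole of a Teichm\"uller product.

\begin{lemma}\label{L:onto}
A rigid model in which $\iota:C\to P$ is a biholomorphism is piecewise flat.
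\end{lemma}

\begin{proof}
The real translations of $z$ induce a one-parameter subgroup of $\Aut(P)$. By H.~Cartan's theorem
on products of bounded domains \cite[Chapter~5]{Na}, this subgroup acts on each factor separately.
If it acts trivially on $\T_i$, then $\iota_i$ is independent of $z$, and we set
$u_i:\equiv-\infty$. Otherwise $\dim\T_i=1$, by Result~\ref{R:royden}. In a suitable realisation
of $\T_i$, the action is by translations of $\Hp$, rotations of $\D$, or dilations of $\Hp$.
Accordingly,
\[
 \iota_i(z,w)=az+h(w),\qquad e^{iaz}h(w),\qquad\text{or}\qquad e^{az}h(w),
\]
where $a\in\R\setminus\{0\}$ and $h$ is holomorphic on $G$. Since $\im z$ is unbounded above on
$C$, the third case is impossible, and $a>0$ in the first two. In these cases, set
$u_i:=-a^{-1}\im h$ and $u_i:=a^{-1}\log|h|$ respectively.

The formula for $\iota_i(z,w)$ gives a point of $\T_i$ precisely when $\im z>u_i(w)$. So
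$\rho\geq\max_iu_i$. Equality holds, for otherwise $\iota(z,w)$ would converge in $P$ as
$z\to i\rho(w)$. Hence $G$ is the union of the finitely many closed sets $\{\rho=u_i\}$, and the
union of their interiors is dense. On these interiors $\rho$ is both convex and harmonic, so it is
locally affine.
\end{proof}

\begin{proposition}\label{P:rigid}
Every rigid model is piecewise flat.
\end{proposition}

\begin{proof}
We argue by induction on the dimension $N$; there is nothing to prove when $N=1$. Let $N\geq2$ and
let $G_0\Subset G$ be a ball. We must find an open subset of $G_0$ on which $\rho$ is affine.

\smallskip
\noindent\emph{Case 1: $E(w_0)=0$ for some $w_0\in G_0$.} Consider any blow-up at
$p=(i\rho(w_0),w_0)$. By Lemma~\ref{L:blowup}$(b)$, the range of the linear part of $A$ lies in
$E(w_0)$. So $A\equiv p$. By Lemma~\ref{L:blowup}$(c)$, \eqref{E:graham} and
Lemma~\ref{L:standard}$(b)$, the map $\iota'$ is a biholomorphism. By Lemma~\ref{L:onto}, the
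blow-up is piecewise flat. Proposition~\ref{P:patch} now gives the desired open set.

\smallskip
\noindent\emph{Case 2: $E(w)\neq0$ for all $w\in G_0$.} By Lemma~\ref{L:faces} and
Proposition~\ref{P:key}, for each $w$ there is a set $I(w)$ with $\ker d\iota_{I(w)}=E(w)$ at all
points of $C$ over $w$. By Baire's theorem, there are a set $I$, a number
$0<\eps<\dist(G_0,\bdy G)$ and a ball $G_1\subset G_0$ with the following property: for a dense
set of $w\in G_1$, we have $I(w)=I$, and \eqref{E:face} holds for all $(b,u)\in E(w)$ of length at
most $\eps$.

The subbundle $D:=\ker d\iota_I$ is continuous, of some rank $k$ with $1\leq k\leq N-1$. By
continuity, over $G_1$ it depends on $w$ only, and
\begin{equation}\label{E:bigface}
 \rho(w+u)=\rho(w)+\im b\quad\forall w\in G_1,\ \forall(b,u)\in D(w)\text{ with }|(b,u)|\leq\eps.
\end{equation}
In particular, $D(w)\subset E(w)$. Fix $w_0\in G_1$, and let $L$ be a complement of $\pi(D(w_0))$
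in $\C^{N-1}$. Let $G_L$ be a ball about $0$ in $L$, so small that $w_0+G_L\Subset G_1$ and that
$D(w)$ is uniformly transverse to $\C\times L$ for $w\in w_0+G_L$. Put
\[
 C_L:=\{(z,u)\in\C\times G_L:\im z>\rho(w_0+u)\},\qquad \iota_L(z,u):=\iota_I(z,w_0+u).
\]

We claim that $(C_L,\C\times G_L,\iota_L)$ is a model. Its target $P_I$ has the correct dimension,
$N-k$. Let $(z,u)\in C_L$ lie in a fixed compact subset of $\C\times G_L$, and write
$q=(z,w_0+u)$. In the estimates below, the implied constants depend on that compact set. Given
$v\in\C\times L$, choose $v'\in D(w_0+u)$ such that the components of $d\iota(v+v')$ outside $I$
vanish. Then
\[
 \|v+v'\|_q\lesssim\iota^*\kappa(q;v+v')=\iota_L^*\kappa((z,u);v).
\]
By transversality, and because the sets $\core_C(q)$ are uniformly bounded,
\[
 |v|+|v'|\lesssim|v+v'|\lesssim\|v+v'\|_q.
\]
By \eqref{E:bigface}, $\|v'\|_q\leq|v'|/\eps$. Altogether,
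$\|v\|_q+|v|\lesssim\iota_L^*\kappa((z,u);v)$. The norm of $v$ with respect to the domain $C_L$ is
$\lesssim\|v\|_q+|v|$, so the claim is proved.

By the inductive hypothesis, the restriction of $\rho$ to $w_0+L$ is affine near some
$w_1\in w_0+G_L$. Then $\pi(E(w_1))$ contains both $L$ and $\pi(D(w_1))$, so it is all of
$\C^{N-1}$. Thus $\rho$ is affine near $w_1$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:convex}]
Let $F:\OM\to\T$ be a biholomorphism, and suppose that $\OM$ is locally convexifiable at $p$ by
means of a map $\chi$. Shrink the domain of $\chi$ so that its image is a ball $U$ centred at
$\chi(p)$. Let $C$ be the image of the part of $\OM$ in that domain, and put
$\iota:=F\circ\chi^{-1}$ on $C$. By Lemma~\ref{L:standard}$(a)$ and \eqref{E:graham},
$(C,U,\iota)$ is a model. Moreover, $\iota(q)\to\bdy\T$ as $q\to U\cap\bdy C$.

Take a complex line through $\chi(p)$ that meets $C$. Its intersection with $C$ is a planar convex
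domain, which has a tangent line at some boundary point $p'\in U$. Choose affine coordinates in
which $p'=0$, the complex line is $\{w=0\}$, the tangent is the real axis, and the planar domain
lies above it. Then $p'$ is admissible.

By Propositions~\ref{P:rigid} and~\ref{P:patch}, after an affine change of coordinates there are a
disc $\Delta\subset\C$ and a ball $B\subset\C^{N-1}$, both centred at $0$, such that
\[
 0\in\bdy C,\qquad \Delta\times B\Subset U,\qquad C\cap(\Delta\times B)=V\times B,
\]
where $V$ is a planar convex domain. A Riemann map $\phi:\Hp\to V$ extends to a homeomorphism of
the closures in the sphere. So it takes some real interval into $\Delta\cap\bdy V$. The map
$\Phi(\zt,w):=\iota(\phi(\zt),w)$ therefore satisfies the hypothesis of
Lemma~\ref{L:fatou}$(c)$, and is independent of $w$. As $N\geq2$, this contradicts the injectivity
of $\iota$.
\end{proof}

\begin{remark}
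If $C$ is a convex domain, bounded or not, and $\iota:C\to\T$ is a biholomorphism, then
$(C,\C^N,\iota)$ is a model. So the same argument gives another solution of Siu's original
problem, one that does not involve the Carath\'eodory metric.
\end{remark}

\section{The proof of Theorem~\ref{T:smooth}}\label{S:smooth}

Let $F:\OM\to\T$ be a biholomorphism, and suppose that $\bdy\OM$ contains a relatively open smooth
hypersurface $\Sigma$. Locally, at least one side $V$ of $\Sigma$ lies in $\OM$. As $\OM$ is
pseudoconvex, the Levi form of $\Sigma$ with respect to $V$ is non-negative. After shrinking
$\Sigma$, we may assume that it has constant rank $m$. Then $\Sigma$ is smoothly foliated by complex
manifolds of dimension $k:=N-1-m$, tangent to the kernel of the Levi form \cite{Fre}. We show that
each of the cases $m=0$ and $m\geq1$ is impossible.

\begin{proof}[The proof of Theorem~\ref{T:smooth} when $m=0$]
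Choose coordinates in which $V$ is the region above a graph $\im z=\rho(\re z,w)$, with
$\rho(0)=0$ and $d\rho(0)=0$. The leaves are graphs $z=\phi(s,w)$, where $s$ is a real parameter,
$\phi$ is smooth, and $\phi$ is holomorphic for $w$ in a fixed ball. The arc
$\gamma(s):=\phi(s,0)$ bounds the planar slice $V_0:=\{z:(z,0)\in V\}$.

Apply Lemma~\ref{L:fatou}$(b)$ after a conformal map of $\Hp$ onto a smoothly bounded subdomain of
$V_0$ adjacent to the arc. We find that $F(\cdot,0)$ has a degenerate non-tangential limit at
$\gamma(s)$ for almost every $s$. For such $s$, Lemma~\ref{L:fatou}$(a)$ shows that the maps
$w\mapsto F(\phi(s,w)+it,w)$ converge locally uniformly to a constant as $t\to0^+$. Put
$a(s):=\partial_{w_1}\phi(s,0)$. By Cauchy's estimates, the two quantities
\[
 \big(\partial_{w_1}F+a(s)\,\partial_zF\big)(\gamma(s)+it,0)\qquad\text{and}\qquad
 t\,\partial_zF(\gamma(s)+it,0)
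\]
are uniformly bounded, and both tend to $0$ as $t\to0^+$ for almost every $s$.

Let $\tilde a$ be a smooth function near the arc such that $\tilde a\circ\gamma=a$ and
$\bar\partial\tilde a$ vanishes to infinite order on the arc. The $\C^N$-valued function
\[
 g(z):=\partial_{w_1}F(z,0)+\tilde a(z)\,\partial_zF(z,0)
\]
is then bounded on $V_0$ near the arc, and has vertical limit $0$ at almost every $\gamma(s)$.
Extend $g$ by $0$ across the arc. By Stokes' theorem and dominated convergence, the distributional
derivative $\bar\partial g$ is the extension by $0$ of $(\bar\partial\tilde a)\,\partial_zF$. This
extension is smooth, because each derivative of $F$ grows at most like a negative power of the
distance to $\Sigma$. Hence $g$ is smooth, and so it vanishes to infinite order on the arc.

The determinant $\det dF(z,0)$ is unchanged if we replace the column $\partial_{w_1}F$ by $g$. The
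other columns are $O(1/t)$ at $\gamma(s)+it$. So this holomorphic function of $z$ tends to $0$ along
the arc, and must vanish identically. This is impossible, as $F$ is a biholomorphism.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:smooth} when $m\geq1$]
\emph{Step 1: a normal form.} Choose holomorphic coordinates $(z,u,w)\in\C\times\C^m\times\C^k$
such that $\{z=0,\,u=0\}$ is a leaf. A defining function for $V$ has the form
\[
 r=\im\big(a(w)z+b(w)\cdot u\big)+O(|z|^2+|u|^2),
\]
and we may assume that $a(0)\neq0$. Since the leaf is tangent to the kernel of the Levi form,
$\bar\partial(b/a)=0$. Replace $z$ by $z+(b/a)\cdot u$ and divide $r$ by $|a|$. The linear part of
$r$ becomes $-\im(e^{i\vartheta(w)}z)$ for a smooth real function $\vartheta$.

The functions $t^{-1}r(tz,0,w)$ converge to this linear part in $\mathcal{C}^2$ on compact sets as
$t\to0^+$. So the boundary of $\{-\vartheta(w)<\arg z<\pi-\vartheta(w)\}$ has non-negative Levi
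form. Thus $-\vartheta$ and $\vartheta$ are both plurisubharmonic, and $\vartheta=\re h$ with $h$
holomorphic. Replacing $z$ by $e^{ih(w)}z$ and rescaling $r$, we get
\begin{equation}\label{E:normal}
 r=-\im z+Q_w(u)+O(|z|^2+|z||u|+|u|^3).
\end{equation}
Here $Q_w$ is a real quadratic form on $\C^m$ that depends smoothly on $w$. The Hermitian part of
$Q_0$ is positive definite. After subtracting a holomorphic quadratic polynomial in $u$ from $z$,
and making a linear change in $u$, we have $Q_0(u)=|u|^2$. Then $\im z+K|z|^2>|u|^2/2$ on $V$ near
$0$, for some $K>0$. Finally, replace $z$ by $z/(1-iKz)$, which preserves the form
\eqref{E:normal}. Let $V'$ be the part of $V$ in a small box $\{|z|,|u|<\delta,\ |w|<\eps\}$. We
now have
\[
 V'\subset M_0:=\{\im z>|u|^2/4\}\times\{|w|<\eps\}.
\]
We choose the box so that the leaves through all points of $\Sigma$ near $0$ are holomorphic graphs
over $\{|w|<\eps\}$ that lie in it.

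\smallskip
\noindent\emph{Step 2: scaling.} Let $\delta_t(z,u,w):=(tz,\sqrt t\,u,w)$ and
$V_t:=\delta_t^{-1}(V')$. These domains lie in the taut domain $M_0$. As $t\to0^+$, the functions
$t^{-1}r\circ\delta_t$ converge in $\mathcal{C}^2$ on compact sets to $Q_w(u)-\im z$. Put
\[
 M:=\{\im z>Q_w(u),\ |w|<\eps\}\subset M_0,\qquad S:=M\cap\{w=0\}.
\]
The Levi form of the limit hypersurface is non-negative, so $Q$ is plurisubharmonic in $(u,w)$.
Also, $S$ is biholomorphic to the ball in $\C^{m+1}$.

Holomorphic discs in $V_t$ centred at a fixed $q\in M$ subconverge to a disc in $M_0$ on which
$Q-\im z\leq0$. By the maximum principle, this disc lies in $M$. Hence
$\liminf_{t\to0}\kappa_{V_t}(q;v)\geq\kappa_M(q;v)$. Apply Proposition~\ref{P:limit} to the maps
$F\circ\delta_t$, along a sequence $t\to0^+$. For $q\in S$ we have $\delta_tq\to0$. So
Lemma~\ref{L:standard}$(a)$ shows that the resulting map $\iota:M\to P$ satisfies
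\begin{equation}\label{E:lower}
 \iota^*\kappa(q;v)\geq c\,\kappa_M(q;v)\quad\forall q\in S,\ \forall v\in\C^N.
\end{equation}

\smallskip
\noindent\emph{Step 3: automorphisms of $M$.} Let $\mathcal{U}$ be the set of holomorphic maps
$\eta:\{|w|<\eps\}\to\C^m$ for which
\[
 Q_w(u+\eta(w))-Q_w(u)=2Q_w(u,\eta(w))+Q_w(\eta(w))
\]
is pluriharmonic in $(u,w)$. Here $Q_w(\cdot,\cdot)$ is the associated real bilinear form. The set
$\mathcal{U}$ is clearly closed under addition. The two terms on the right are the odd and even
parts in $u$, so they are separately pluriharmonic for $\eta\in\mathcal{U}$. Thus $\mathcal{U}$ is
a real vector space.

We claim that every $u_0\in\C^m$ equals $\eta(0)$ for some $\eta\in\mathcal{U}$. Take points of
$\delta_t^{-1}(\Sigma)\cap\{w=0\}$ converging to $(i|u_0|^2,u_0,0)$. The rescaled leaves through
them are holomorphic graphs over $\{|w|<\eps\}$ that lie in $\overline{M_0}$. They subconverge to a
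graph $(z(w),\eta(w),w)$ with $\eta(0)=u_0$ and $Q_w(\eta(w))=\im z(w)$. Consequently, the functions
\[
 s^{-1}\big[Q_w(\eta(w)+su)-Q_w(\eta(w))\big],\qquad s>0,
\]
are plurisubharmonic. So is their limit $2Q_w(u,\eta(w))$ as $s\to0$. Being odd in $u$, this limit
is pluriharmonic, which proves the claim.

Choose such an $\eta$ depending $\R$-linearly on $u_0$. Write
$Q_w(u+\eta(w))-Q_w(u)=\im H(u,w)$, with $H$ holomorphic and $\re H(0,0)=0$. Then
\[
 g_{u_0}(z,u,w):=(z+H(u,w),\,u+\eta(w),\,w)
\]
is an automorphism of $M$ that preserves $S$ and depends continuously on $u_0$. The map
$(\zt,u_0)\mapsto g_{u_0}(\zt,0,0)$ is a homeomorphism of $\Hp\times\C^m$ onto $S$. At the point
$g_{u_0}(\zt,0,0)$, let $E$ be the image under $dg_{u_0}$ of the space of $w$-directions. This
defines a continuous complement to $TS$ along $S$.

\smallskip
\noindent\emph{Step 4: $S$ is a Teichm\"uller product.} At $q=(\zt,0,0)$, the inclusion
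$M\subset M_0$ gives
\begin{equation}\label{E:axis}
 \kappa_M(q;v)\geq c\left(\frac{|v_z|}{\im\zt}+\frac{|v_u|}{\sqrt{\im\zt}}+|v_w|\right).
\end{equation}
The sum of the first two terms is comparable to $\kappa_S(q;(v_z,v_u))$. Transporting this by the
maps $g_{u_0}$, we get
\begin{equation}\label{E:split}
 \kappa_M(q;v+v')\geq c\,\kappa_S(q;v)\quad\forall q\in S,\ v\in T_qS,\ v'\in E_q.
\end{equation}
By \eqref{E:lower} and \eqref{E:axis}, Proposition~\ref{P:key} applies to each map
$\iota\circ g_{u_0}$, with $q_0=0$ and with the space of $w$-directions as the subspace. So each
point of $S$ belongs to one of the sets $\{q\in S:\ker d\iota_I=E_q\}$. These finitely many sets
are closed and pairwise disjoint, and $S$ is connected. Hence a single $I$ serves for all of $S$,
and $\dim P_I=m+1$.

Given $v\in T_qS$, choose $v'\in E_q$ such that the components of $d\iota(v+v')$ outside $I$
vanish. By \eqref{E:lower} and \eqref{E:split},
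\[
 \iota_I^*\kappa(q;v)=\iota^*\kappa(q;v+v')\geq c\,\kappa_S(q;v).
\]
By Lemma~\ref{L:standard}$(b)$, $\iota_I:S\to P_I$ is a biholomorphism. The ball is not a product
of domains of lower dimension; this is classical, and is also a case of
\cite[Theorem~1.1]{BBG}. So $P_I$ is a single Teichm\"uller space, of dimension $m+1\geq2$, and it
is biholomorphic to the ball. This contradicts Result~\ref{R:royden}.
\end{proof}

\end{document}
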